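\documentclass[11pt]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{exa}{Example}
\newcommand{\R}{{\bf R}}
\newcommand{\bY}{{\bf Y}}
\newcommand{\bV}{{\bf V}}
\newcommand{\bT}{{\bf T}}
\newcommand{\bC}{{\bf C}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tu}{\tilde u}

\begin{document}

\title[Soap Films Spanning Analytic Wires]
{Finite Structure and Boundary Regularity for Soap Films Spanning Analytic Wires}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a soap film in $\R^3$ spanning a real analytic wire is a finite, piecewise smooth complex up to the wire: it has finitely many faces, triple curves and tetrahedral points. Here a soap film is a sliding minimal set which contains the wire. The main step describes the film near a boundary point whose tangent cone is the Y cone with its spine tangent to the wire, the case left open in David's boundary regularity theory. Either the wire is itself a triple curve near such a point, or the point is isolated and a single triple curve touches the wire there, with order of contact $4/3,\ 2,\ 8/3,\dots$.
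\end{abstract}

\maketitle

\section{Introduction}

Plateau observed that a soap film consists of smooth sheets, which meet in threes along curves, which in turn meet in fours at points. Taylor \cite{T} proved these laws for Almgren's minimal sets \cite{A1}, away from the wire $\Gamma$ that carries the film. Her theorem does not prevent sheets, triple curves and tetrahedral points from accumulating at $\Gamma$. For this reason Gulliver and Yamada \cite{GY} proved their density estimates in a class ${\mathcal S}_\Gamma$ defined by hypothesis: finite unions of smooth faces, each $C^1$ up to a piecewise $C^1$ boundary. They expected every soap film to belong to this class. In this paper we confirm that expectation for real analytic wires without vertices.

We use David's sliding form of Almgren's definition.

\begin{defn}
Let $\Gamma\subset\R^3$ be a finite union of disjoint, regular, real analytic Jordan curves. A {\em soap film spanning} $\Gamma$ is a compact set $\Sigma\supset\Gamma$ of finite area, equal to the support of its area measure, such that $\Area(\Sigma)\le\Area(f_1(\Sigma))$ for every homotopy $f_s:\Sigma\to\R^3$ of the following kind: $f_0$ is the identity, $f_1$ is Lipschitz, $f_s(\Gamma)\subset\Gamma$, and for some ball $B$ of radius less than a fixed $r_0>0$, $f_s$ is the identity outside $B$ and maps $\Sigma\cap B$ into $B$.
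\end{defn}

The tangent cones at the wire were determined recently by De Lellis and Glaudo \cite{DG1}, \cite{DG2}; compare the conjectures of Lawlor and Morgan \cite{LM}.

\begin{known}[\cite{DG2}]\label{cones}
Let $L$ be the tangent line to $\Gamma$ at $p$. A tangent cone to $\Sigma$ at $p$ is one of the following: a half-plane bounded by $L$; a union $\bV_\alpha$ of two such half-planes at an angle $\alpha\in[2\pi/3,\pi]$; a union $\bY$ of three such half-planes at equal angles; or the cone $\bT$ over the edges of a regular tetrahedron, with $L$ passing through the midpoints of two opposite edges.
\end{known}

We write $\bV=\bV_{2\pi/3}$, and speak of $\bV$-points, $\bY$-points and $\bT$-points of $\Gamma$. David \cite{D3} described $\Sigma$ near points where the cone is a half-plane or $\bV_\alpha$. At a $\bY$-point he proved that the tangent cone is unique, but even the local topology of $\Sigma$ remained unknown; see \cite{DG1}. The existence theorem of David and Labourie \cite{DL} has a hypothesis designed to exclude such points. Our main result is the following.

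\begin{thm}\label{main}
Let $\Sigma$ be a soap film spanning the analytic wire $\Gamma$. There is a finite set $Z\subset\Sigma$ with these properties.

{\rm (1)} Near a point of $\Sigma\setminus(\Gamma\cup Z)$, $\Sigma$ is an analytic minimal surface, or three such surfaces meeting at $120^\circ$ along an analytic curve.

{\rm (2)} Near a point of $\Gamma\setminus Z$, $\Sigma$ consists of one, two or three minimal surfaces bounded by $\Gamma$, analytic up to $\Gamma$ and otherwise disjoint.

{\rm (3)} Near a point of $Z$, $\Sigma$ is homeomorphic to the cone over a finite graph, and its faces and edges are $C^1$ up to that point.

In particular $\Sigma$ is homeomorphic to a finite polyhedron, and $\Sigma\in{\mathcal S}_\Gamma$.
\end{thm}

The principal ingredient is the description of $\bY$-points.

\begin{thm}\label{Ythm}
Let $p\in\Gamma$ be a $\bY$-point. In a neighborhood of $p$, one of the following holds.

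{\rm (1)} $\Sigma$ consists of three analytic minimal surfaces meeting at $120^\circ$ along $\Gamma$.

{\rm (2)} $\Sigma$ consists of three sheets meeting along a single $C^1$ curve, which is tangent to $\Gamma$ at $p$ and meets $\Gamma$ nowhere else. Each half of $\Gamma\setminus\{p\}$ lies in one of the sheets, which may be creased along it. There are no other singularities. A point $y$ of the curve satisfies
$$\dist(y,\Gamma)=|y-p|^{\lambda+o(1)},\qquad\text{for some }\lambda\in\{\tfrac43,\,2,\,\tfrac83,\,\tfrac{10}3,\dots\}.$$
\end{thm}

The proof compares $\Sigma$ with {\em model films}, for which alternative (1) holds exactly. The models are given by Bj\"orling's formula, and this is where analyticity is used. In Section \ref{area} we show that the deviation of $\Sigma$ from a model almost minimizes a Dirichlet integral, among functions whose boundary values lie in a union of three rays. That variational problem is studied in Section \ref{tripod}. In Section \ref{uc} we prove that $\Sigma$ cannot be approximated by models to infinite order unless it is a model. The theorems follow in Section \ref{reg}.

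Several tools are borrowed: Almgren's frequency function and his idea of removing the average of the sheets \cite{A2}, the three-annulus arguments of Allard--Almgren and Simon \cite{AA}, \cite{S}, and the slicing of triple junctions in \cite{LM}. A classical prototype for our finiteness statement is Lewy's theorem on the thin obstacle problem \cite{L2}.

All the arguments are local. They therefore apply along the open edges of a graph with analytic edges, as in \cite{GY}. We prove nothing at the vertices of such a graph.

\section{Tangent Cones and Known Regularity}

We shall use the following results.

\begin{known}[\cite{D2}]\label{limits}
For $y\in\Sigma$ and small $r$, the area of $\Sigma$ in the ball of radius $r$ about $y$ lies between $cr^2$ and $Cr^2$. A Hausdorff limit of dilations of $\Sigma$, with factors tending to infinity, is sliding minimal with respect to the limit of the wires, and the area measures converge. The limits about a fixed center are cones, all of the same density.
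\end{known}

\begin{known}[\cite{T}, \cite{D1}, \cite{D3}]\label{eps}
Suppose that in a small ball $\Sigma$ is sufficiently close to one of the cones below, in Hausdorff distance divided by the radius. Then the following holds in a concentric ball of proportional radius.

{\rm (1)} If the ball misses $\Gamma$ and the cone is a plane, $\bY$ or $\bT$, then $\Sigma$ is the image of the cone under a $C^{1,\beta}$ diffeomorphism which is $C^1$-close to the identity.

{\rm (2)} If the ball is centered on $\Gamma$ and the cone is a half-plane or $\bV_\alpha$, $2\pi/3<\alpha\le\pi$, then $\Sigma$ consists of one or two $C^{1,\beta}$ graphs of small slope, bounded by $\Gamma$.

{\rm (3)} If the ball is centered on $\Gamma$ and the cone is $\bV$, then $\Sigma$ consists of two $C^{1,\beta}$ graphs of small slope, bounded by a common $C^{1,\beta}$ curve $\Gamma'$ which is a graph over $\Gamma$, and of a thin $C^{1,\beta}$ face between $\Gamma$ and $\Gamma'$ wherever these differ.

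Moreover, the tangent cone at a $\bY$-point of $\Gamma$ is unique.
\end{known}

Triple curves are analytic by \cite{KNS}, and the faces in (2) are analytic up to $\Gamma$ by \cite{L1}. The $\bT$-points of $\Gamma$ can be treated at once by the method of \cite{AA}.

\begin{lem}\label{Tlem}
At a $\bT$-point $p\in\Gamma$ the tangent cone is unique. Near $p$, $\Sigma$ consists of eight faces, bounded by $\Gamma$ and four triple curves, all $C^1$ up to $p$.
\end{lem}

\begin{proof}
Let $p=0$. By Theorem \ref{eps}, in each small annulus $\Sigma$ is a $C^1$-small perturbation of a cone $\bT\supset L$, two of whose six faces are cut by $L$. So only uniqueness has to be proved.

The linearized problem concerns harmonic functions on the eight sectors which vanish on $L$, and which have sum zero and equal conormal derivatives along each triple line. A solution of degree one is an infinitesimal change of the eight unit normals. It keeps the normals balanced at the triple lines, and keeps those of the cut faces orthogonal to $L$. Adding the four balancing conditions, we see that the jump of the normal across $L$ is the same, up to sign, for both cut faces. This jump is orthogonal to $L$ and to the normals of both cut faces, so it vanishes. We are left with an infinitesimal isometry of the six edges of a regular tetrahedron. This is a rotation, and its axis must be $L$.

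Fix a small $q$ and put
$$a_k=q^{k/2}+\min_{\bT\supset L}\ \sup\{\dist(y,\bT)/|y| : y\in\Sigma,\ q^{k+1}\le|y|\le q^k\}.$$
We claim that $a_k\le\frac12\max(a_{k-1},a_{k+1})$ for large $k$. Otherwise, along a subsequence, write the dilated film as a graph over the best cone in the three annuli, and divide by $a_k$. The deviation of the wire from $L$ is $o(a_k)$. By the Schauder estimates for the elliptic junction problem \cite{KNS}, the graphs converge to a solution $u$ of the linearized problem. Modulo rotations, $\sup|u|/|y|$ is at least $1/2$ in the middle annulus and at most $2$ in the other two. Expand $u$ in eigenfunctions of the self-adjoint problem on the link. Apart from the rotation, all degrees are bounded away from $1$, so these inequalities are incompatible if $q$ is small. This proves the claim. Since $a_k\to0$, it follows that $a_{k+1}\le a_k/2$ for large $k$, and the best cones converge.
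\end{proof}

\section{Harmonic Functions with Boundary Values in a Tripod}\label{tripod}

Write points of $\R^3$ as $(x,z)$ with $x\in\R^2$, and let $L$ be the $z$-axis. Let $e_1,e_2,e_3\in\R^2$ be unit vectors at angles of $120^\circ$, in counterclockwise order. Let $n_j$ be $e_j$ turned by $90^\circ$, and $P_j=\{(\rho e_j,z):\rho\ge0\}$. We treat two cases together:
$$\text{case Y: } I=\{1,2,3\};\qquad \text{case V: } I=\{2,3\};\qquad \bC=\bigcup_{j\in I}P_j.$$

We identify $\xi\in\R^2$ with the triple $(\xi\cdot n_j)_j$, whose sum is zero. Then $\xi+\bY$ contains $L$ exactly when $\xi$ lies on one of the rays spanned by
$$b_1=(0,1,-1),\qquad b_2=(-1,0,1),\qquad b_3=(1,-1,0).$$
In case Y, let $\cT$ be the union of these rays, and put $\bC_\xi=\xi+\bY$ for $\xi\in\cT$. In case V, let $\cT$ be the first ray, and let $\bC_\xi$ be $\xi+\bC$ together with the strip between $\xi+L$ and $L$.

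Our functions are defined on parts of the half-plane $\{t=z+i\rho:\rho\ge0\}$, whose boundary we call the {\em axis}. They take values in $\R^I\subset\R^3$. Let $D_r(z)$ be the half-disc of radius $r$ about a point $z$ of the axis, including its diameter, and let $D_r=D_r(0)$. Put
$$\|u\|_r^2=\int_0^\pi|u(re^{i\omega})|^2\,d\omega,\qquad \bar u=\sum_{j\in I}u_j.$$

\begin{defn}
A function $u\in H^1$ is {\em admissible} if its trace on the axis lies in $\cT$. It is a {\em minimizer} if it minimizes $\int|\nabla u|^2$ among admissible functions which agree with it outside a compact set.
\end{defn}

The map $R(v)=\sum_j\min(v_{j+1}^+,v_{j+2}^-)\,b_j$ is a Lipschitz retraction of $\R^I$ onto $\cT$, and it acts continuously on $H^1$. Approximating the two terms of $v=R(v)+(v-R(v))$ separately, we see that Lipschitz functions are dense among admissible ones. Given admissible $u,v$ and a cutoff function $\zeta$, put $f=\zeta v+(1-\zeta)u$ and
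$$[v,u]_\zeta=f+R(f)-\zeta R(v)-(1-\zeta)R(u).$$
This function is admissible. It equals $v$ where $\zeta=1$, and equals $u$ where $\zeta=0$ or $u=v$. Also
\begin{equation}\label{glue}
|\nabla[v,u]_\zeta|\le C\big(|\nabla u|+|\nabla v|+|u-v|\,|\nabla\zeta|\big).
\end{equation}
Patching in this way, in a thin annulus carrying little energy, shows that a weak $H^1$ limit of minimizers is a minimizer and that the convergence is locally strong.

The constraint does not couple $\bar u$, which vanishes on the axis, to the {\em mean-free part} $X=(u_j-\bar u/|I|)_{j\in I}$. So if $u$ is a minimizer, then $\bar u$ is harmonic and $X$ is a minimizer.

\begin{lem}\label{linear}
Let $u$ be a minimizer on $D_1$, with mean-free part $X$.

{\rm (a)} $u$ is locally H\"older continuous, and $\sup_{D_r}|X|\le C\|X\|_{2r}$.

{\rm (b)} If $X\not\equiv0$, the frequency $N(r)=r\frac{d}{dr}\log\|X\|_r$ is nondecreasing. It is constant only if $X$ is homogeneous.

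{\rm (c)} Suppose $X\not\equiv0$ is homogeneous of degree $\lambda>0$. In case Y, $\lambda\in\frac23{\bf Z}$ and $X(\pm1)\ne0$. In case V, $\lambda\in\frac12{\bf Z}$, $\lambda\ge1$, and $X$, $\nabla X$ do not both vanish at $1$ or at $-1$.

{\rm (d)} $\int_{D_r}|\nabla u|^2\le Cr^{4/3}\int_{D_1}|\nabla u|^2$.
\end{lem}

\begin{proof}
Let $E(r)$ be the energy in a half-disc of radius $r$, and let $a,b\in\cT$ be the values at its corners. Put $\xi=a$ if $a$ and $b$ lie on one ray, and $\xi=0$ otherwise. Then $|\xi-a|\le|a-b|$, and the conical extension of the boundary values with vertex value $\xi$ is admissible. Hence $E(r)\le CrE'(r)$, which gives a H\"older estimate.

Since $\cT$ is a cone, the variations $(1+s\zeta)X$ are allowed. So are radial variations of the domain. The first kind gives Caccioppoli's inequality and $\int_{D_r}|\nabla X|^2=N(r)\|X\|_r^2$, which completes (a). The second gives $\|X_\omega\|_r=\|rX_r\|_r$. Then (b) follows from the Cauchy--Schwarz inequality, as in \cite{A2}.

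For (c), write $X=r^\lambda(A\cos\lambda\omega+B\sin\lambda\omega)$. On a half-axis where $X\neq0$ we have $X\cdot X_\rho=0$. On a half-axis where $X=0$ we have $X_\rho\cdot b\le0$ for all $b\in\cT$. In either event $X\cdot X_\omega=0$ for $\omega=0,\pi$, that is,
$$A\cdot B=0,\qquad(|A|^2-|B|^2)\sin2\lambda\pi=0.$$
In case Y, $\sum b_j=0$, so vanishing on a half-axis would force $X_\rho=0$ there, and hence $X\equiv0$. Thus $X(\pm1)$ are nonzero points of $\cT$, and the angle between them is $0$ or $2\pi/3$. By the displayed equations this angle is $\pm\lambda\pi$ modulo $2\pi$. In case V, $A$ and $B$ are parallel, so one of them vanishes and $2\lambda\in{\bf Z}$. If $\lambda=1/2$, then after a reflection $X=cr^{1/2}\sin(\omega/2)\,b_1$ with $c>0$. This violates $X_\rho\cdot b_1\le0$. The last assertion of (c) is clear from the formula for $X$.

For (d) it suffices to consider $X$. At a zero of $X$ on the axis, blowing up shows that $N(0+)$ is one of the degrees in (c), so $N\ge2/3$. By (b), $E(r)/r^{4/3}$ is nondecreasing about such a point. In a half-disc whose diameter contains no zero, the trace lies in one open ray. There the components of $X$ extend harmonically by even or odd reflection, so $E(r)/r^2$ is nondecreasing. Use the second fact up to the zero nearest the origin, and the first beyond it.
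\end{proof}

\section{Area Estimates near a Model Film}\label{area}

\subsection{Model films}
Let $p$ be a $\bY$-point or a $\bV$-point. Let $\gamma(z)$ be the arclength parametrization of $\Gamma$ with $\gamma(0)=p$, and let $f_1,f_2$ be an analytic orthonormal frame of the normal bundle. These extend holomorphically to a disc. Fix a small constant $c_0$.

\begin{defn}
A {\em model of radius} $r$ is a holomorphic function $\theta$ on $\{|t|<r\}$, real on the axis, with $r^k|\theta^{(k)}|\le c_0$ for $1\le k\le10$. Its {\em sheets} are
$$S_j^\theta(t)={\rm Re}\,\gamma(t)+{\rm Im}\int_0^t\nu_j,\qquad
\nu_j=\cos(\theta+\tfrac{2\pi j}3)f_1+\sin(\theta+\tfrac{2\pi j}3)f_2.$$
\end{defn}

The sheets are conformally parametrized minimal surfaces through $\Gamma$ with conormals $\nu_j$, so they meet at $120^\circ$. To straighten them, use the hexagonal norm $|x|=\max_j|x\cdot e_j|$ on $\R^2$. For a set $U$ in the half-plane put $\widehat U=\{(x,z):z+i|x|\in U\}$, and let $B_r=\widehat{D_r}$. Write $S_j^\theta=\gamma(z)+\rho\nu_j(z)+\rho^2F_j(z,\rho)$, and let $A(z)$ be the linear isometry with $A(z)e_j=\nu_j(z)$. The chart
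$$\Phi^\theta(x,z)=\gamma(z)+A(z)x-\tfrac43\sum_j(x\cdot n_{j+1})(x\cdot n_{j+2})F_j(z,x\cdot e_j)$$
is defined on $B_r$, and $\Phi^\theta(\rho e_j,z)=S^\theta_j(z+i\rho)$. The distance from $\Sigma$ to the models is
$$d(r)=\inf_\theta\ \sup\{\dist(y,\bC):y\in B_r,\ \Phi^\theta(y)\in\Sigma\},$$
where the infimum is over models of radius $r$. This function is nondecreasing, and $d(r)=o(r)$.

For the rest of this section we fix a model of small radius, dilate so that $r=1$, and work in its chart. The metric $g$ of the chart is Euclidean along $L$, and the planes containing the $P_j$ are minimal for $g$. We have $|\nabla^kg|\le\kappa^k$ for $1\le k\le3$, where $\kappa$ is small when $c_0$ is. We assume that
$$\Sigma\cap B_1\text{ lies within a small distance }\eps\text{ of }\bC.$$
Passing to a ball of radius $s$ centered on $L$ replaces $(\kappa,\eps)$ by $(s\kappa,\eps/s)$.

Put $\delta=C_0\eps$, with $C_0$ a large constant. We consider only points at distance at least $100\delta$ from $\partial B_1$. By Theorem \ref{limits}, in any ball of radius at least $\delta/10$ the film is relatively close to a union of some of the $P_j$, and has nearly the same area. All the $P_j$ with $j\in I$ occur at unit scale. By a chain of overlapping balls, they occur everywhere. So by Theorem \ref{eps}(1), $\Sigma\cap\{|x|\ge\delta/2\}$ is a union of minimal graphs
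$$x=\rho e_j+u^0_j(z,\rho)\,n_j,\qquad j\in I,\qquad |u_j^0|\le\eps,$$
of small slope, which satisfy the usual interior estimates. Nothing is assumed about the topology of $\Sigma$ in the remaining tube.

\subsection{Slices}
In the plane at height $z$ define three {\em terminals}: $q_j=\delta e_j+u^0_j(z,\delta)n_j$ for $j\in I$, and $q_1=0$ in case V.

\begin{lem}\label{conn}
The three terminals lie in one component of the slice of $\Sigma\cap\{|x|\le\delta\}$ at height $z$.
\end{lem}

\begin{proof}
Let $B$ be the closed round ball of radius $\delta$ about $(0,z)$. Let $A$ be the union of $L\cap B$ with a thin regular neighborhood of $\bC\cap\partial B$ in $\partial B$, containing $\Sigma\cap\partial B$ in its interior. If the lemma fails, some simple closed polygon in the plane at height $z$ misses $A\cup(\Sigma\cap B)$ and separates one terminal $q_j$ from the others, $q_k$ and $q_l$.

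Let $\Delta$ be the disc $(P_k\cup P_l)\cap B$, pushed off $L$ with its boundary fixed so as to lose area $c\delta^2$. In case Y, let $F=A\cup(P_j\cap B)\cup\Delta$ if $L$ passes on the side of $q_j$, and $F=A\cup((P_k\cup P_l)\cap B)$ if not. In case V, let $F=A\cup\Delta$ if $j=1$, and $F=A\cup(P_k\cap B)$ if $\{j,k\}=\{2,3\}$. In each case $F$ has less area than $\Sigma\cap B$, and is homotopy equivalent to a circle. The inclusion $A\to F$ represents the class in $H^1(A;{\bf Z})$ given by linking with the polygon. This class extends over $A\cup(\Sigma\cap B)$, so the inclusion extends to a Lipschitz map of that set into $F$. The map fixes $L$ and $\Sigma\cap\partial B$, and this contradicts minimality.
\end{proof}

Almost every slice therefore contains a tree made of three arcs $l_j$, possibly degenerate, from a point $\xi'$ to the terminals. Let $\ell(z)$ be the length of the slice minus $|I|\delta$. Since $\sum_j(q_j-\xi')\cdot e_j=|I|\delta$,
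\begin{equation}\label{slice}
\ell=\sum_j\int_{l_j}(1-l_j'\cdot e_j)+(\text{length off the tree}),\qquad
\int_{l_j}|l_j'-e_j|\le C(\sqrt{\delta\ell}+\ell).
\end{equation}
Define the {\em excess} $\mu$, a measure on the half-plane, as follows. On $\{\rho>\delta\}$ it has density $\sum_j\big(\sqrt{1+|\nabla u_j^0|^2}-1\big)$. The rest of its mass is on the axis, where
$$\mu(A)=\cH^2(\Sigma_A)-|I|\,\delta\,|A|=\int_A\ell\,dz+\int_{\Sigma_A}(1-|\nabla^\Sigma z|)\,d\cH^2 .$$
Here $\Sigma_A=\Sigma\cap\{z\in A,\ |x|\le\delta\}$, and $\cH^2$ is Euclidean area in the chart. The same expression with $\delta/2$ in place of $\delta$ is also nonnegative. Hence the interior estimates give
\begin{equation}\label{grad}
\rho\,|\nabla u^0(z,\rho)|\le C\mu(D_{2\rho}(z))^{1/2}+C\eps\rho^2\qquad(\rho\ge\delta).
\end{equation}
Put $m(z)=\delta^2+\mu(D_{10\delta}(z))^{1/2}$ and $\xi(z)=R(u^0(z,\delta))$. Note that $m\le C\delta$.

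\begin{lem}\label{height}
For $|z'-z|\le2\delta$ and $\delta\le\rho\le2\delta$,
$$\delta|\nabla u^0(z',\rho)|+|u^0(z',\rho)-\xi(z)|\le Cm(z).$$
In the region $\{|z'-z|\le\delta,\ |x|\le2\delta\}$, each of $\Sigma$ and $\bC_{\xi(z)}$ lies within $C\sqrt{\delta m(z)}$ of the other.
\end{lem}

\begin{proof}
Write $m=m(z)$. The gradient bound is \eqref{grad}. The other statements are trivial unless $m/\delta$ is small.

Call a height $z'$ good if $\ell(z')\le Km^2/\delta$. The bad heights within $2\delta$ of $z$ have measure at most $\delta/K$. Since $L\subset\Sigma$, the film has area at least $cm\delta$ in $\{|x|\le m,\ |z'-z|\le2\delta\}$. By \eqref{slice}, a tree has length at most $C(m+\ell)$ in $\{|x|\le m\}$. If no tree at a good height met this set, the area would be at most $C(m\delta/K+m^2)$. So for $K$ large, one does. By \eqref{slice} its branch point is within $Cm$ both of $\cT$ and of $u^0(z',\delta)$. This proves the first statement.

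Let $h=C_1\sqrt{\delta m}$. By \eqref{slice}, the tree is within Hausdorff distance $h$ of the slice of $\bC_{\xi(z)}$, except for a set of heights of measure at most $C\delta m^2/h^2<h$. So the points of $\Sigma$ farther than $h$ from $\bC_{\xi(z)}$ have area at most $C(m^2+\delta^2m^2/h^2)$. For $C_1$ large this is less than $ch^2$, and the lower area bound excludes points at distance $2h$ or more.
\end{proof}

\subsection{Comparison surfaces}
Call a Lipschitz admissible function $v$ {\em tame} if $|v|\le\delta/10$ and $v$ is independent of $\rho$ for $\rho\le\delta$. Let $G(v)$ be the surface which consists of the graphs of the $v_j$ where $|x|\ge\delta$, and whose slice at height $z$ agrees with that of $\bC_{v(z,0)}$ where $|x|\le\delta$. It contains $L$.

Let $\tu$ equal $\xi(z)$ for $\rho\le\delta$, equal $u^0$ for $\rho\ge2\delta$, and be linear in $\rho$ in between. It is tame, and $|\nabla\tu|\le Cm/\delta$ for $\rho\le2\delta$. So the energy of $\tu$ in a set is at most $C\delta^3$ plus $C$ times the excess of its $20\delta$-neighborhood.

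\begin{lem}\label{comp}
Let $U$ be the part of a half-disc or of a strip $\{\rho\le s\}$ where $z_-\le z\le z_+$, with base and both end segments of length at least $10\delta$. Let $v$ be tame, with $v=\tu$ on $\partial U\cap\{\rho>0\}$. Put
\begin{align*}
E_1&=\delta^{3/2}\big(m(z_+)^{1/2}+m(z_-)^{1/2}\big),\\
E_2&=\int_U\Big(\kappa(|\nabla v|^2+|\nabla\tu|^2)+\kappa\eps(|\nabla v|+|\nabla\tu|)+\kappa^2\eps^2\Big)+\delta\int_{z_-}^{z_+}m\,dz.
\end{align*}
Then, with all areas taken in $\widehat U$,
\begin{gather}
\Area_g(\Sigma)\le\Area_g(G(v))+CE_1,\label{c1}\\
\big|(\Area_g-\cH^2)(\Sigma)-(\Area_g-\cH^2)(G(v))\big|\le CE_2,\label{c2}\\
\mu(U)\le\frac12\int_U|\nabla v|^2+C\int_{U\cap\{\rho\le\delta\}}|\nabla v|^2+C(E_1+E_2).\label{c3}
\end{gather}
\end{lem}

\begin{proof}
In each end face of $\widehat U$, thicken the part of the slice of $G(v)$ in $\{|x|\le3\delta\}$ to width $C\sqrt{\delta m(z_\pm)}$. The two patches have area at most $CE_1$. Let $F$ be their union with $G(v)\cap\widehat U$. In case Y, $F$ is bi-Lipschitz to a contractible finite polyhedron, so it is a Lipschitz retract of $\R^3$. In case V this holds for $F\cup(P_1\cap\widehat U)$, and we retract $P_1\cap\widehat U$ further onto its base and end segments.

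By Lemma \ref{height}, $\dist(y,F)$ is bounded by a multiple of $\dist(y,\partial\widehat U)$ for $y\in\Sigma\cap\widehat U$. So the retraction on $\Sigma\cap\widehat U$, extended by the identity, is a Lipschitz map of $\Sigma$. It fixes $L$, and $\widehat U$ is convex. Minimality gives \eqref{c1}.

Let $f(y,n)$ be the $g$-area element of a plane with normal $n$ at $y$, minus $1$. We first prove \eqref{c2} for $v=\tu$, when only the tube $\{|x|\le2\delta\}$ matters. There $|f|+|\partial_nf|\le C\delta$ and $|\partial_yf|\le C$. Integrate over slices, discard what is off the trees, and replace each tree by the slice of $G(\tu)$. By \eqref{slice} and Lemma \ref{height}, over a range of heights of length $\delta$ the area changes by $O(\delta m)$. The integrals of the changes in normal and in position are $O(\delta m)$ and $O(\delta^2m)$. The total error is thus $O(\delta\int m)$.

Next we compare $G(v)$ with $G(\tu)$. On the graph of $v_j$ the integrand of $\Area_g-\cH^2$ is
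$$f^0+f^1v_j+f^2\cdot\nabla v_j+O(\kappa^2v_j^2+\kappa|v_j||\nabla v_j|+\kappa|\nabla v_j|^2).$$
Here $f^1={\rm div}f^2$ because $P_j$ is minimal, and $f^0,f^2$ vanish on the axis. So the integral over $U$ of the first three terms depends only on the outer boundary values. The sheets begin at $\rho=v(z,0)\cdot e_j$ rather than at $\rho=0$. Up to errors of the kind already listed, this adds $\int\beta_z(v(z,0))\,dz$, where $\beta_z$ is a quadratic form of size $O(\kappa)$. The values of this term for $v$ and $\tu$ differ by at most $C\kappa\eps\int_U|\partial_\rho(v-\tu)|$. This proves \eqref{c2}.

Finally, since $\sum e_j=0$, the first two terms on the right of \eqref{c3} bound $\cH^2(G(v))-|I||U|$. So \eqref{c3} follows from \eqref{c1} and \eqref{c2}.
\end{proof}

\begin{lem}\label{blow}
Consider a sequence of such situations, in a fixed ball larger than $B_1$, with $\kappa\to0$, $\eps\to0$ and $\mu(D_1)\le M^2$, where $\kappa\eps+\eps^{7/6}=o(M)$. Along a subsequence there are constants $\xi_k\in\cT$ such that $(\tu-\xi_k)/M$ converges weakly in $H^1_{\rm loc}(D_1)$ to a function $u_\infty$, and $\mu/M^2\to\frac12|\nabla u_\infty|^2$ as measures. Either $\xi_k=0$ and $u_\infty$ is a minimizer, or $|\xi_k|/M\to\infty$ and $u_\infty$ minimizes with its trace constrained to a line.
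\end{lem}

\begin{proof}
By the Poincar\'e and trace inequalities, the average of $\tu$ over $D_{1/2}$ is within $CM$ of some $\xi_k\in\cT$. If $\xi_k/M$ is bounded, replace $\xi_k$ by $0$. Otherwise we may assume that the $\xi_k$ lie on one ray, and then the trace of $u_\infty$ lies in the line of that ray. Any limit of $\mu/M^2$ is at least $\frac12|\nabla u_\infty|^2$.

Let $v$ be a competitor for $u_\infty$, and let $b>0$. Choose a half-annulus $A$ surrounding the support of $v-u_\infty$, in a neighborhood of which $\mu/M^2$ has mass at most $b$. Let $v'$ be a close Lipschitz approximation to $v$ obeying the constraint. Put
$$v_k=\big[\xi_k+Mv'(z,(\rho-\delta)^+),\ \tu\big]_\zeta,$$
where $\zeta$ falls from $1$ to $0$ in the inner half of $A$ and is independent of $\rho$ for $\rho\le\delta$. After projection onto the ball of radius $\delta/10$ in $\R^I$, $v_k$ is tame for large $k$.

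Choose $z_\pm$ in the outer half of $A$ with $m(z_\pm)^2\le C_A\delta M^2$. Then $E_1\le C_A\delta^{7/4}M^{1/2}=o(M^2)$, and also $E_2=o(M^2)$. Let $D$ be the half-disc enclosed by $A$. By \eqref{glue} and \eqref{c3},
$$\limsup\mu(D)/M^2\le\frac12\int_D|\nabla v|^2+Cb.$$
Since $b$ is arbitrary, $u_\infty$ minimizes. The choice $v=u_\infty$ gives the convergence of the measures.
\end{proof}

Put $w=\eps^{1/5}$. We deduce that for small $\eps$, if $D_{2s_0}(z)\subset D_1$, then
\begin{equation}\label{morrey}
\mu(D_s(z))\le C(s/s_0)^{6/5}\big(\mu(D_{s_0}(z))+\eps^2\big)\qquad(w\le s\le s_0).
\end{equation}
Indeed, suppose $\mu(D_s(z))\le M^2$, with $s\ge w$ and $M\ge\eps s^{3/5}$. After dilation the parameters are $s\kappa$, $\eps/s$, $M/s$. They satisfy the hypotheses of Lemma \ref{blow} as $s,\eps\to0$, because
$$\frac{\kappa\eps}{M/s}\le s^{2/5},\qquad \frac{(\eps/s)^{7/6}}{M/s}\le\eps^{1/6}s^{-23/30}\le\eps^{1/75}.$$
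Lemma \ref{linear}(d), or reflection in the case of a line, now gives a fixed $q<1$ with $\mu(D_{qs}(z))\le q^{6/5}M^2$ whenever $s$ and $\eps$ are small. Iteration proves \eqref{morrey}. Since the exponent $6/5$ exceeds $1$, a thin strip along the axis carries little excess.

\subsection{The linearized problem}
Let $k_j$ be the component of $d\Phi^\theta(n_j)$ along the unit normal $N_j$ of the $j$th sheet. It equals $1$ on the axis, and $kv=(k_jv_j)_j$ is the normal displacement of $G(v)$. Carry the expansion in the proof of Lemma \ref{comp} to second order. By the second variation formula, the quadratic part of the area integrand is that of the Jacobi operator, plus the divergence of a multiple of $v_j^2$. Thus for tame $v$ with $|\nabla v|\le C\eps^{0.9}$ and given outer boundary values,
\begin{equation}\label{taylor}
\Area_g(G(v))={\rm const}+\tfrac12Q(kv)+O(\eps^{2.7}),
\end{equation}
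where
$$Q(u)=\int\Big(|\nabla u|^2-\sum_jV_ju_j^2\Big)+\int\beta_z(u(z,0))\,dz.$$
Here $\Delta+V_j$ is the Jacobi operator of the $j$th sheet in the conformal parameter $t$, and $\beta_z$ is a quadratic form. Enlarging $\kappa$, we may assume that $V_j$ and $\beta_z$ have $C^2$ norm at most $\kappa$. We write $V\cdot u=\sum_jV_ju_j$.

From now on $\eta=|\log\eps|^{-4}$, and $A\lesssim B$ means $A\le|\log\eps|^CB$.

\begin{prop}\label{approx}
For small $\eps$ there is an admissible function $u$ on $D_{1-\eta}$, with $|u|\le C\eps$, $\int|\nabla u|^2\lesssim\eps^2$ and $|\nabla u|\lesssim\eps^{0.92}$, such that:

{\rm (a)} in $B_{1-\eta}$, each of $\Sigma$ and $G(u/k)$ lies within $\eps^{1.05}$ of the other;

{\rm (b)} $Q(u)\le Q(v)+\eps^{2.03}$ for every admissible $v$ which equals $u$ on the semicircle and satisfies $|v|\le\sup|u|+\eps$ and $|\nabla v|\le\eps^{0.9}$;

{\rm (c)} $|\bar u-h_0|\le\eps^{1.05}$, where $\Delta h_0=-V\cdot u$ and $h_0=0$ on the axis.
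\end{prop}

\begin{proof}
Let $U$ be a rectangle on the axis, with sides a small multiple of $\eta$. Apply \eqref{c3} with $v=\zeta\tu$, where
$$\zeta=\big(1-\dist(\,\cdot\,,\partial U\cap\{\rho>0\})/\max(\rho,\delta)\big)^+.$$
Since $|\nabla v|\le C\eps/\max(\rho,\delta)$, the energy of $v$ is at most $C\eps^2|\log\eps|$. Also $E_1\le C\eps^2$, and the terms of $E_2$ involving $\tu$ can be absorbed. So $\mu(U)\lesssim\eps^2$. Then \eqref{morrey} gives $\mu(D_s(z))\lesssim\eps^2s^{6/5}$ for $|z|\le1-\eta/3$ and $w\le s\le c\eta$. By \eqref{grad} and Lemma \ref{height}, in $D_{1-\eta/2}$ we have
$$\mu(\{\rho\le3w\})\lesssim\eps^{2.04},\qquad m\lesssim\eps^{1.12},\qquad
|\nabla u^0|\lesssim\begin{cases}\eps^{1.12}/\rho,&\delta\le\rho\le w,\\ \eps\rho^{-2/5},&\rho\ge w.\end{cases}$$
Let $u^*$ equal $R(u^0(z,w))$ for $\rho\le w$, equal $u^0$ for $\rho\ge2w$, and be linear in $\rho$ in between. Then $|u^*-\tu|\lesssim\eps^{1.12}$ and $|\nabla u^*|\lesssim\eps^{0.92}$. Put $u=ku^*$. The stated bounds follow, and Lemma \ref{height} gives (a).

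For (b), let $v^0=[u^*,\tu]_\zeta$, where $\zeta$ falls from $1$ to $0$ between the radii $1-0.9\eta$ and $1-0.8\eta$ and is independent of $\rho$ for $\rho\le\delta$. Take $z_\pm=\pm(1-0.7\eta)$, and let $U$ be the corresponding part of $D_{1-0.6\eta}$. The function $v^0$ equals $u^0$ for $\rho\ge2w$, and has energy $\lesssim\eps^{2.04}$ in $\{\rho\le2w\}$. Apply \eqref{c2} in that strip and use $\mu\ge0$. This gives
$$\Area_g(G(v^0))-\Area_g(\Sigma)\lesssim\eps^{2.04}.$$
Let $v^1$ equal $v/k$ in $D_{1-\eta}$ and $v^0$ outside. Make it tame by reparametrizing $\rho\in[0,2\delta]$ where $\zeta=1$; this changes $Q$ by $O(\eps^{2.8})$. By \eqref{c1},
$$\Area_g(\Sigma)-\Area_g(G(v^1))\lesssim\eps^{2.06}.$$
Add the two inequalities, and use \eqref{taylor} in the region where $\zeta=1$.

For (c), let $h_0$ solve the equation with the boundary values of $\bar u$. These vanish on the axis and have Lipschitz constant $\lesssim\eps^{0.92}$. Hence $|h_0|+|\bar u|\lesssim\eps^{1.12}$ for $\rho\le2w$. For $\rho\ge2w$, the minimal surface equation gives $|\Delta u_j+V_ju_j|\lesssim\eps^2w^{-3}=\eps^{1.4}$. The maximum principle completes the proof.
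\end{proof}

\section{Unique Continuation}\label{uc}

\subsection{Changing the model}
Let $\varphi$ be holomorphic and real on the axis, and put $\nu_j^\perp=\partial\nu_j/\partial\theta$. Changing $\theta$ in the direction $\varphi$ produces the {\em twist field}
$$J_j[\varphi]=N_j\cdot{\rm Im}\int_0^t\varphi\,\nu_j^\perp,\qquad j\in I.$$
It satisfies $\Delta J_j+V_jJ_j=0$, and on the axis $J_j=0$ and $\partial_\rho J_j=\varphi$. Admissible functions have sum zero on the axis. Hence, for admissible $u,v$ with the same outer boundary values,
\begin{equation}\label{inv}
Q(v)-Q(u)=Q(v-J)-Q(u-J).
\end{equation}
Put $f=\int_0^t\varphi$ and $h={\rm Im}f$. Then $h$ is an arbitrary harmonic function vanishing on the axis, and $\|f\|_r=\sqrt2\,\|h\|_r$ is nondecreasing in $r$. The vectors $N_j$ and $\nu_j^\perp$ are $C^1$-close to one constant vector. Integration by parts therefore gives, after enlarging the small number $\kappa$ again,
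\begin{equation}\label{twist}
\|J_j-h\|_r\le\kappa\|h\|_r,\qquad\text{and hence}\qquad\|J\|_r\le C\|\bar J\|_r.
\end{equation}

\begin{lem}\label{change}
In the situation of Proposition \ref{approx}, suppose $\eps^{0.001}\le r\le1-\eta$.

{\rm (a)} If $|\varphi|\le\eps^{0.9}$ on $\{|t|<r\}$, then $d((1-\eta)r)\le C\sup_{D_r}|u-J[\varphi]|+\eps^{1.04}$.

{\rm (b)} For some $\varphi$, $\ \sup_{D_{(1-\eta)r}}|u-J[\varphi]|\le Cd(r)+\eps^{1.04}$.
\end{lem}

\begin{proof}
(a) By Cauchy's estimates, $\theta+\varphi$ is a model of radius $(1-\eta)r$, and its chart differs from $\Phi^\theta$ by much less than $\eta r$. In the chart $\Phi^\theta$ its sheets are the graphs of $J[\varphi]/k$, up to an error $\eps^{1.5}$. Now use Proposition \ref{approx}(a).

(b) Let $\theta'$ be a model of radius $r$ within $d(r)+\eps^2\le2\eps$ of $\Sigma$, with its sheets numbered to match those of $\theta$. Put $\varphi=\theta'-\theta$. Then $S_j^{\theta'}-S_j^\theta={\rm Im}\int_0^t\varphi\,\tilde\nu$, where $\tilde\nu$ is an average of the vectors $\nu_j^\perp$ of the intermediate models. Integrating by parts as above, this difference is $hN_j$ up to an error of norm $\kappa\|h\|_s$ on each semicircle $|t|=s$.

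Let $s\le(1-\eta/4)r$. As long as the difference is at most $\eta/10$ on $D_s$, the points $S_j^{\theta'}(t)$, $t\in D_s$, lie well inside the chart $\Phi^\theta$. They are within $C\eps$ of $\Sigma$, and hence of the sheet $S_j^\theta$, which is a graph of small slope. So $\|f\|_s\le C\eps$. Since $f'$ is bounded, the difference is then at most $C\eps^{1/2}$ on $D_s$. By continuity in $s$, these bounds hold up to $s=(1-\eta/4)r$. Thus $|\varphi|\le\eps^{0.9}$ for $|t|\le(1-\eta/2)r$. The description of the sheets in (a) now gives the estimate for $\rho\ge\delta$. The Lipschitz bounds extend it to $\rho\le\delta$.
\end{proof}

\begin{cor}\label{limit}
Consider a sequence of models with radii tending to zero and $\eps\to0$, such that the dilated films converge to a cone congruent to $\bC$. Along a subsequence, $u/\eps$ converges uniformly on $D_{1/2}$ to a minimizer. Its mean-free part satisfies, for $s<1/4$,
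$$c\|X\|_s\le\liminf d(s)/\eps\le\limsup d(s)/\eps\le C\|X\|_{2s}.$$
\end{cor}

\begin{proof}
A limit of the models has flat sheets, so it is constant. Hence $\kappa\to0$ on compact sets. Proposition \ref{approx}(b) with $v=(1-\eps^{0.015}\zeta^2)u$, for a cutoff function $\zeta$, gives $\int\zeta^2|\nabla u|^2\le C\eps^2$. Hence $\mu(D_{3/4})\le C\eps^2$. By \eqref{morrey} and \eqref{grad}, $|\nabla u^0|\le C\eps\rho^{-2/5}$ for $\rho\ge w$ in $D_{2/3}$, so a subsequence of $u/\eps$ converges uniformly. The limit is a minimizer by Lemma \ref{blow}. Its mean is harmonic, and so is a limit of twist fields divided by $\eps$. By \eqref{twist}, a twist field of size $O(\eps)$ has mean-free part $o(\eps)$. The inequalities now follow from Lemma \ref{change}.
\end{proof}

\subsection{A three circles inequality}
Compactness suffices when $d$ decays at a bounded rate. To exclude faster decay we need an estimate which is uniform in the rate. Put $\sigma=10^{-5}$.

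\begin{prop}\label{three}
Let $r$ be small, $d(r)\le\alpha\le r^2$ with $\alpha>0$, and $1\le\tau\le|\log\alpha|^3$. Suppose $r''<r$ satisfies $(r''/r)^\tau\ge\alpha^\sigma$ and $d(r'')\le\alpha(r''/r)^\tau$. Then
$$d(r')\le|\log\alpha|^C\,\alpha\,(r'/r)^\tau\qquad(r''\le r'\le r).$$
\end{prop}

\begin{proof}
Apply Proposition \ref{approx} with $\eps=2\alpha/r$. Since $\tau\eta\le1$ and $d$ is monotone, changing radii by factors $1+O(\eta)$ costs only a constant. So we may assume that $u$ is defined on $D_{1+\eta}$. By Lemma \ref{change}(b), we may also assume that for some $r_1<1$ and some twist field $J'$,
\begin{equation}\label{inner}
\|u-J'\|_{r_1}\le C\eps r_1^\tau,\qquad r_1\ge r_1^\tau\ge\eps^{3\sigma}.
\end{equation}
By Lemma \ref{change}(a), it suffices to find a twist field $J=J[\varphi]$, with $|\varphi|\le\eps^{0.9}$, such that
\begin{equation}\label{goal}
\sup_{D_{(1-\eta)r}}|u-J|\lesssim\eps r^\tau\qquad(r_1\le r\le1).
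\end{equation}

{\em Step 1: the choice of $J$.} Put
$$W(r)=\max(r,r_1)^{-\tau},\qquad \|f\|_*^2=\int_0^{1+\eta}W^2\|f\|_r^2\,dr.$$
For $f=\sum f_n(r)\sin n\omega$, let $\cG f$ have the coefficients
$$-\frac1{2n}\Big(r^{-n}\int_0^rs^{1+n}f_n\,ds+r^n\int_r^{R_n}s^{1-n}f_n\,ds\Big),$$
where $R_n=r_1$ for $n\le\tau$ and $R_n=1+\eta$ for $n>\tau$. Then $\Delta\cG f=f$, and $\cG f=0$ on the axis. In each integral the factor $(s/r)^{\pm n}$ is at most $W(s)/W(r)$. So by Minkowski's inequality
$$W(r)\|\cG f\|_r\le C\|f\|_*,$$
with $C$ independent of $\tau$ and $r_1$.

Consider the harmonic functions $h$ vanishing on the axis, with the norm $\|\cdot\|_*$, and let $J$ be the twist field of $h$. The operator $h\mapsto\bar J+\cG(V\cdot J)$ maps this space to itself. By \eqref{twist} it is within $C\kappa$ of $|I|$ times the identity. So we can solve
$$\bar J+\cG(V\cdot J)=h_0+\cG(V\cdot u),$$
with $\|h\|_*\le C\eps^{1-3\sigma}$. On $D_1$, the functions $\varphi$, $J$ and $\nabla J$ are then $\lesssim\eps^{1-3\sigma}$.

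Put $U=u-J$. Then $\bar U=\bar u-h_0-\cG(V\cdot U)$, so $W\|\bar U\|_r\le\eps+C\kappa\|U\|_*$. For any twist field $J''$, \eqref{twist} applied to $J''-J$ gives $\|U\|_r\le C\|u-J''\|_r+C\|\bar U\|_r$. Take $J''=0$, and then $J''=J'$ as in \eqref{inner}. We obtain
\begin{equation}\label{ends}
W(r)\|U\|_r\le C\eps+C\kappa\|U\|_*\qquad\text{for }1\le r<1+\eta\text{ and for }r=r_1.
\end{equation}

{\em Step 2: two identities.} Use the variable $s=\log r\le0$. Put $s_1=\log r_1$, $\hat s=\max(s,s_1)$, and
$$H(s)=\int_0^\pi|U|^2d\omega,\qquad a(s)=\int_0^\pi|U_s|^2d\omega,\qquad b(s)=\int_0^\pi|U_\omega|^2d\omega.$$
Then $Q(U)=\int(a+b+p)\,ds$ on $D_1$, where $p$ collects the terms containing $V_j$ and $\beta_z$. Let $p_1$ be obtained from $p$ by differentiating its coefficients with respect to $s$. By Sobolev's inequality on $[0,\pi]$,
\begin{equation}\label{low}
|p|+|p_1|\le C\kappa e^s(H+\sqrt{Hb}).
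\end{equation}
By \eqref{inv} and Proposition \ref{approx}(b), we may compare $U$ with $(1+\varsigma\zeta(s))U$ and with $U(s+\varsigma\psi(s),\omega)$, for $\varsigma=\pm\eps^{0.015}$. Here $\zeta$ and $\psi$ are Lipschitz and vanish at $s=0$. The result is
\begin{align}
\int\big(2\zeta(a+b+p)+\zeta'H'\big)\,ds&=O(\eps^{2.01}),\label{outer}\\
\int\big(\psi'(a-b-p)-\psi p_1\big)\,ds&=O(\eps^{2.01}).\label{domain}
\end{align}
Indeed, every $\zeta$ and $\psi$ used below has Lipschitz norm $\lesssim\eps^{-9\sigma}$ as a function of $t$. So the size conditions of Proposition \ref{approx}(b) hold, and the terms of second order in $\varsigma$ are $\lesssim\varsigma^2\eps^{2-24\sigma}$.

Take $\zeta=(r-e^s)^+$ in \eqref{outer}. With \eqref{low} this gives, for $r_1\le r\le1$,
\begin{equation}\label{cacc}
\int_{-\infty}^{\log r}\big(e^sH+(r-e^s)(a+b)\big)\,ds\le CrH(\log r)+C\eps^{2.01}.
\end{equation}
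Put $y=e^{-2\tau s}H$ and $S=\eps^2+\max_{[s_1,0]}y$. By \eqref{cacc} with $r=r_1$,
\begin{equation}\label{mass}
\int_{-\infty}^0(1+\hat s^2)\,W^2He^s\,ds\le CS.
\end{equation}
Next take $\zeta=\phi^2$ in \eqref{outer}, where $\phi=|\hat s|e^{\hat s/2}W$. Since $H'^2\le4aH$, we get
\begin{equation}\label{wcacc}
\int\phi^2b\,ds\le C\int(\phi'^2+e^s\phi^2)H\,ds+C\eps^{2.01}\le C\tau^2S.
\end{equation}

{\em Step 3: $y$ is almost convex.} Let $\chi$ be the Green's function of $-d^2/ds^2$ on $[s_1,0]$ with pole $s_0$, extended by zero. Thus $0\le\chi\le|s|$. Take $\zeta=\chi e^{-2\tau s}$ and $\psi=\int_s^0\zeta$, so that $0\le\psi\le|\hat s|W^2/(2\tau)$. From \eqref{outer} and \eqref{domain},
$$\int(4\zeta a+\zeta'H')\,ds\le2\int\psi|p_1|\,ds+C\eps^{2.01}.$$
By \eqref{low}, \eqref{mass}, \eqref{wcacc} and the Cauchy--Schwarz inequality, the integral on the right is at most $C\kappa S$; the factors of $\tau$ cancel. On the left use $a\ge\tau H'-\tau^2H$, which says that $\int|U_s-\tau U|^2\ge0$. The integrand is then at least $\chi'y'+2\tau(\chi y)'$. Hence
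$$y(s_0)\le\max\big(y(s_1),y(0)\big)+C\kappa S+C\eps^{2.01}.$$
By \eqref{ends} and \eqref{mass}, $\|U\|_*^2\le CS$, and both end values are at most $C\eps^2+C\kappa S$. Since $\kappa$ is small, $S\le C\eps^2$.

By \eqref{cacc}, the energy and the mean square of $U$ on $D_{(1-\eta)r}$ are now $\lesssim\eps^2r^{2\tau}$. The averages of $U$ over two successive dyadic discs about a point differ by at most $C$ times the square root of the energy. After $C|\log\eps|$ such steps, the Lipschitz bound controls the remaining oscillation. This proves \eqref{goal}.
\end{proof}

\begin{thm}\label{order}
If $d(r)>0$ for all small $r$, then
$$\lambda:=\liminf_{r\to0}\frac{\log d(r)}{\log r}<\infty.$$
\end{thm}

\begin{proof}
Put $F(s)=-\log d(e^{-s})$ for $s\ge s_0$, and suppose that $F(s)/s\to\infty$. Let $\psi(y)=y+\sqrt y$. For $\beta=2^{-n}$ put
$$M(\beta)=\sup_{s\ge s_0}\big(s-\beta\psi(F(s))\big).$$
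This is finite, and it tends to infinity as $\beta\to0$. Choose $s_\beta$ attaining the supremum to within $\beta$, and put $y=F(s_\beta)$. Since $M(\beta)-M(2\beta)\le\beta+\beta\psi(y)$, we must have $y\ge\beta^{-1/2}$ for arbitrarily small $\beta$. Fix such a $\beta$.

Put $s_\pm=s_\beta\pm\beta\sigma y/4$. Then $s_-\ge M(\beta)-\beta$ is large. By the choice of $s_\beta$,
$$F(s_\pm)\ge y_\pm:=\psi^{-1}\big(\psi(y)-1\pm\sigma y/4\big).$$
Apply Proposition \ref{three} with
$$r=e^{-s_-},\qquad r''=e^{-s_+},\qquad \alpha=e^{-y_-},\qquad \tau=\frac{y_+-y_-}{s_+-s_-}.$$
Its hypotheses hold, since $y_-\ge y/2\ge2s_\beta$, $\ y_+-y_-\le\sigma y/2$ and $1\le\tau\le1/\beta\le y^2$. At $r'=e^{-s_\beta}$ we obtain
$$y\ge\tfrac12(y_++y_-)-C\log y.$$
But $(\psi^{-1})''\ge cy^{-3/2}$ in this range, so $\frac12(y_++y_-)\ge y-1+c\sqrt y$. This is a contradiction for large $y$.
\end{proof}

\section{Regularity along the Wire}\label{reg}

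Let $\Lambda$ be the discrete set of degrees allowed by Lemma \ref{linear}(c).

\begin{lem}\label{annulus}
For each $\tau>0$ outside $\Lambda$ there is $q\in(0,1)$ such that, for all small $r$,
$$d(qr)\ge q^\tau d(r)\quad\Longrightarrow\quad d(q^2r)\ge q^\tau d(qr).$$
In case V this holds uniformly for the functions $d$ centered at all $\bV$-points near $p$.
\end{lem}

\begin{proof}
There are $b>0$ and $K>1$ such that $N(r)\le\tau+b$ implies $N(r/K)\le\tau-b$, for every mean-free minimizer. Otherwise compactness and Lemma \ref{linear}(b) would produce a homogeneous minimizer of degree $\tau$.

Fix a small $q$, and suppose the lemma fails along a sequence. Corollary \ref{limit} applies with $\eps=2d(r)/r$; for moving centers its hypothesis follows from Theorem \ref{eps}(3). The limit satisfies
$$\|X\|_{1/2}\le C,\qquad\|X\|_{2q}\ge cq^\tau,\qquad\|X\|_{q^2}\le Cq^\tau\|X\|_{2q}.$$
The first two inequalities give $N(2q)\le\tau+b$ if $q$ is small. Hence $\|X\|_{q^2}\ge c'q^{\tau-b}\|X\|_{2q}$, with $c'$ independent of $q$. For small $q$ this contradicts the third.
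\end{proof}

If $d(r)=0$ for some $r$, then by Montel's theorem $\Sigma$ coincides near $p$ with the sheets $S^\theta_j$, $j\in I$, of a model. We then call $p$ a {\em model point}.

Suppose $p$ is not a model point. Then $1\le\lambda<\infty$, by Theorem \ref{order}. Let $\tau<\lambda<\tau'$ be positive numbers outside $\Lambda$. The hypothesis of Lemma \ref{annulus} for $\tau$ fails at all small $r$, since otherwise it would persist and give $\lambda\le\tau$. For $\tau'$ it holds at arbitrarily small $r$, and then persists. As $d$ is monotone, for small $r$ and all $s\le1$ we get
\begin{equation}\label{double}
c_{\tau'}s^{\tau'}d(r)\le d(sr)\le C_\tau s^\tau d(r).
\end{equation}

Given $r_k\to0$ and a large integer $K$, apply Corollary \ref{limit} at the radii $Kr_k$. Measure lengths in the half-plane in units of $r_k$, and displacements in units of $d(r_k)$. Along a diagonal subsequence we obtain mean-free minimizers $X^K$ on $D_{K/2}$. By \eqref{double}, with constants independent of $K$,
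$$\|X^K\|_2\ge c,\qquad\|X^K\|_s\le C\max(s^\tau,s^{\tau'})\quad(s<K/4).$$
So a subsequence of the $X^K$ converges locally uniformly to a nonzero minimizer $X$ on the half-plane, with $N(0+)\ge\lambda\ge N(\infty)$. Therefore
\begin{equation}\label{hom}
X\text{ is homogeneous of degree }\lambda,\qquad\text{and}\qquad\lambda\in\Lambda.
\end{equation}

\begin{proof}[Proof of Theorem \ref{Ythm}]
At a model point (1) holds. Otherwise $\lambda\ge1$ is a multiple of $2/3$, by \eqref{hom}. By Lemma \ref{linear}(c), $X$ has no zero on the part of the axis where $1/2\le|z|\le2$. The same is true of $X^K$ for some large $K$.

So for $r_k/2\le|z|\le2r_k$, the length of $\xi(z)$ is comparable to $d(r_k)$, and hence to the radius $\delta$ of the tube. By Lemma \ref{height} and the bound for $m$ in the proof of Proposition \ref{approx}, near height $z$ the film is within Hausdorff distance $o(\delta)$ of $\xi(z)+\bY$. The wire lies inside one face of this cone, at distance comparable to $\delta$ from its spine.

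Now apply Theorem \ref{eps}(1), and Theorem \ref{eps}(2) with $\alpha=\pi$, in balls of radius a small multiple of $|\xi(z)|$. On each side of $p$ the tube contains exactly one triple arc, at distance comparable to $d(r_k)$ from $\Gamma$. The wire lies in one of the three sheets, and there is no other singularity. Outside the tube $\Sigma$ consists of the graphs of $u^0$. All tangent planes and tangent lines differ by $o(1)$ from the corresponding ones of the tangent cone at $p$, which is unique.

Every sequence $r_k\to0$ has a subsequence with these properties, so they hold in all sufficiently small annuli. The annuli overlap, and this gives the structure in (2). Finally $d(r)=r^{\lambda+o(1)}$ by \eqref{double}.
\end{proof}

\begin{prop}\label{Vprop}
A $\bV$-point which is not a model point is isolated among the $\bV$-points.
\end{prop}

\begin{proof}
Write $d_x$ for the function $d$ centered at a $\bV$-point $x$. By Theorem \ref{eps}(3), $d_x(r)=O(r^{1+\beta})$. So by \eqref{hom}, either $x$ is a model point or its order is at least $3/2$. Lemma \ref{annulus} with $\tau=5/4$ then gives $d_x(sr)\le Cs^{5/4}d_x(r)$, uniformly for $x$ near $p$ and small $r$.

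Suppose there were $\bV$-points $x_k=\gamma(r_k)$ with $r_k\downarrow0$; the other side of $p$ is treated in the same way. A model about $p$ restricts to a model about $x_k$. So by \eqref{double}, for $s\le1/2$,
$$d_{x_k}(sr_k)\le Cs^{5/4}d(2r_k)\le Cs^{5/4}d(r_k).$$
Apply Corollary \ref{limit} to the restricted models. On semicircles of radius $s$ about the point $1$, the norm of $X^K$ is at most $Cs^{5/4}$, and hence so is that of $X$. Thus $X$ and $\nabla X$ vanish at $1$, contrary to Lemma \ref{linear}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Z$ consist of all tetrahedral points of $\Sigma$, on or off $\Gamma$, and of those $\bY$-points and $\bV$-points of $\Gamma$ which are not model points. Statements (1) and (2) follow from Theorems \ref{cones} and \ref{eps}, the analyticity results quoted after them, and the definition of a model point. They show that $Z$ is closed. Each point of $Z$ is isolated in $Z$, by Theorem \ref{eps}, Lemma \ref{Tlem}, Theorem \ref{Ythm} and Proposition \ref{Vprop}. Since $\Sigma$ is compact, $Z$ is finite.

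It remains to check (3) at a $\bV$-point $p\in Z$. By Theorem \ref{eps}(2), the curve $\Gamma'$ of Theorem \ref{eps}(3) can leave $\Gamma$ only at a $\bV$-point. So on each side of $p$, near $p$, it either coincides with $\Gamma$ or is disjoint from it. Thus $\Sigma$ has two main faces and at most two thin faces at $p$.
\end{proof}

\begin{exa}
Every even order in Theorem \ref{Ythm}{\rm (2)} occurs in the local form of the theorem, and that theorem is false for $C^\infty$ wires.
\end{exa}

The cone $\bY$ is minimal with no boundary condition \cite{T}. Hence it is minimal with respect to any wire $\{(f(z)e_1,z)\}$ with $f\ge0$, and the $\bY$-points of this wire are the zeros of $f$. The choice $f=z^{2k}$ gives $\lambda=2k$. If $f$ is only required to be smooth, its zeros can form an arbitrary closed set.

\end{document}
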